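\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\D}{\mathcal D}
\newcommand{\M}{\mathcal M}
\newcommand{\W}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\ua}{u^{\mathrm{app}}}
\newcommand{\uo}{u^{\mathrm{out}}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator*{\esssup}{ess\,sup}

\title[Failure of the $L^1$ vorticity bound]{Failure of the uniform $L^1$ vorticity bound for the two-dimensional Navier--Stokes equations with a no-slip boundary}
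\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for the unforced two-dimensional Navier--Stokes equations with a no-slip boundary, the $L^1$ norm of the vorticity admits no viscosity-independent bound in terms of its initial value and the energy. In the half-plane and in every bounded $C^1$ domain, a generic finite-energy datum with integrable vorticity has unbounded total vorticity in the inviscid limit. In the half-plane there are smooth, bounded data for which the total vorticity diverges at every positive time along a sequence of viscosities.

The building block is a vortex dipole which travels along the wall and leaves behind a wake of logarithmically large total vorticity. To justify Prandtl's expansion for the exponentially long time this requires, we use a radius of analyticity which varies along the wall. A superposition of many weak dipoles then makes the initial energy arbitrarily small.
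\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $\Omega$ be the half-plane $\HH=\{(x,y):y>0\}$ or a bounded planar domain with $C^1$ boundary. A viscous incompressible fluid which adheres to $\partial\Omega$ obeys
\begin{equation}\label{NS}\tag{$NS$}
\begin{cases}
\partial_tu+u\cdot\nabla u-\nu\Delta u+\nabla p=0,\quad \operatorname{div}u=0&\text{in }(0,\infty)\times\Omega,\\
u=0&\text{on }(0,\infty)\times\partial\Omega,\\
u|_{t=0}=u_0&\text{in }\Omega.
\end{cases}
\end{equation}
We write $\omega^\nu=\curl u$ for the vorticity of the Leray solution, and $\omega_0=\curl u_0$.

In the whole plane, $\|\omega^\nu(t)\|_{L^1}\le\|\omega_0\|_{L^1}$ for every $\nu$. This bound and the energy inequality are the basic estimates in the theory of inviscid flows with integrable or measure-valued vorticity \cite{Delort,Majda,VW}. A no-slip wall creates vorticity. Kelliher \cite{Kelliher} proved that, when the inviscid limit holds and the Euler flow slips, no $L^p$ norm of $\omega^\nu$ with $p>1$ stays bounded. He pointed out that the case $p=1$ remains possible. The question is then whether the whole-plane estimate survives in the form
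\begin{equation}\label{question}
\sup_{0<\nu<1}\ \sup_{0<t<\tau}\|\omega^\nu(t)\|_{L^1(\Omega)}\le \mathcal F\big(\|\omega_0\|_{L^1(\Omega)},\|u_0\|_{L^2(\Omega)}\big)
\end{equation}
with $\mathcal F$ locally bounded, or at least whether the left side is finite for each datum in this class. Uniform $L^1$ bounds are known for the Stokes equations in $\HH$ \cite{Abe} and for several classes of symmetric flows \cite{LMNT,GKLMN}. We show that for \eqref{NS} both questions have a negative answer.

\subsection{Main Results}
Let $\D(\Omega)$ be the set of divergence-free fields in $C_c^\infty(\Omega)$. Let $\mathcal X(\Omega)$ be its completion under the norm
\[
\|u\|_{\mathcal X}=\|u\|_{L^2}+\|\curl u\|_{L^1}.
\]
The extension by zero of an element of $\mathcal X(\Omega)$ has curl in $L^1(\R^2)$, so these data carry no vortex sheet on the wall.

\begin{theorem}[Norm inflation]\label{inflation}
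For every $\bar u_0\in\D(\Omega)$ and $\eta,M>0$, there are $u_0\in\D(\Omega)$ and $\nu,t\in(0,\eta)$ such that
\[
\|u_0-\bar u_0\|_{\mathcal X}<\eta\qquad\text{and}\qquad\|\omega^\nu(t)\|_{L^1}>M.
\]
In particular, \eqref{question} is false. Moreover, for each fixed $\nu>0$,
\begin{equation}\label{superlinear}
\lim_{R\to\infty}\frac1R\sup\big\{\|\omega^\nu(t)\|_{L^1}:\ t>0,\ u_0\in\D(\Omega),\ \|\omega_0\|_{L^1}\le R\big\}=\infty .
\end{equation}
\end{theorem}

\begin{theorem}[Blow-up in the inviscid limit]\label{blowup}\leavevmode
\begin{enumerate}
\item[(i)] For every $u_0$ in a dense $G_\delta$ subset of $\mathcal X(\Omega)$,
\[
\limsup_{\nu\to0}\ \esssup_{0<t<\tau}\|\omega^\nu(t)\|_{L^1}=\infty\qquad\text{for every }\tau>0.
\]
\item[(ii)] There are $u_0\in\mathcal X(\HH)\cap L^\infty\cap C^\infty(\overline\HH)$, arbitrarily small in $\mathcal X\cap L^\infty$, and $\nu_n\to0$ such that
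\[
\|\omega^{\nu_n}(t)\|_{L^1}\to\infty\qquad\text{locally uniformly in }t\in(0,\infty).
\]
\item[(iii)] There is $u_0\in\mathcal X(\HH)$, with $u_0\in H^k$ and $\omega_0\in W^{k,1}$ for all $k$, such that
\[
\limsup_{\nu\to0}\ \sup_{t>0}\|\omega^\nu(t)\|_{L^1}=\infty.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
Our mechanism needs a very large number of turnover times. It therefore does not decide whether the left side of \eqref{question} is finite when $\tau<\infty$ and $\omega_0$ is bounded. This includes smooth data in a bounded domain, the setting of \cite{Kelliher}. Also, the vorticity we detect lies near the wall, so our results do not contradict the interior bounds assumed in \cite{CLLV}.
\end{remark}

\subsection{Literature Review}
Uniform $L^1$ vorticity bounds were obtained for circularly symmetric flows in \cite{LMNT} and for other symmetric flows in \cite{GKLMN}; see \cite{GMM} for anisotropic viscosity. Kelliher \cite{Kelliher} showed that, when the inviscid limit holds, such a bound makes the vorticity converge as a measure up to the boundary. Constantin, Lopes Filho, Nussenzveig Lopes and Vicol \cite{CLLV} showed that interior $L^1$ bounds and a non-concentration condition force weak inviscid limits to solve the Euler equations.

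For general data in $\HH$, Abe \cite{Abe} proved that $\|\omega(t)\|_{L^1}\le C\|\omega_0\|_{L^1}$ for the Stokes equations. He used this to solve \eqref{NS} for measures whose atomic part is small compared with $\nu$. Dalibard and Gallay \cite{DG} treated a point vortex of any strength. Most recently, Tan, Wang and Wu \cite{TWW} treated all finite measures and proved, for $\nu=1$, that $\sup_t\|\omega(t)\|_{L^1}\le C(R)$ whenever $\|\omega_0\|_{L^1}\le R$. By scaling, such an estimate is uniform in $\nu$ exactly when $C(R)$ can be taken linear. By \eqref{superlinear}, it cannot.

Prandtl's expansion was justified for analytic data by Sammartino and Caflisch \cite{SC}, and for vorticity supported away from the wall by Maekawa \cite{Maekawa}. For related results on the inviscid limit see \cite{NN,KVW}, and \cite{WYZ} for a point vortex. These are short-time theorems, and without analyticity the expansion can fail \cite{GN}. They do not apply on our time interval, over which the integral of the supremum of the slip velocity is very large.

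\subsection{Proof Strategy}
We take a narrow vortex dipole moving at unit speed at unit distance from the wall. Its total vorticity is of order $\delta^{1/2}$ and it induces a slip velocity of order $\delta$. To first order, the boundary layer dies out quickly behind the dipole. To second order it leaves a wake of amplitude $\delta^2/L$ at distance $L$. This is a localized version of the steady streaming computed by Longuet-Higgins \cite{LH}; boundary layers beneath a convected vortex were studied numerically in \cite{DW}. At time $T=\exp(\delta^{-7/4})$ the wake carries total vorticity of order $\delta^2\log T=\delta^{1/4}$, which is much larger than $\delta^{1/2}$.

The main difficulty is to show that a solution of \eqref{NS} follows this picture until time $T$. The dipole passes each point of the wall only once, so at each point the time integral of the velocity is $O(\delta^{1/4})$. We let the radius of analyticity depend on the point and decrease at a rate adapted to this local velocity. The norms are of the Cauchy--Kovalevskaya type used in \cite{Asano,SC}. To handle the pressure, we deform the Lagrangian coordinates of the Euler flow into the complex domain, as in the method of analytic distortion \cite{Hunziker}, and then freeze the coefficients in time, as in \cite{Tanabe}.

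Finally, we use the many-packet dilution of Ban, Guo and Zhang \cite{BGZ}. A sum of $J$ separated copies with amplitudes $1/J$ has total vorticity of order one and $L^2$ norm of order $J^{-1/2}$, and the outputs of the copies add. Superposition in the far field and a category argument also appear in \cite{BGZ}. As in Cozzi, Harrison and Radke \cite{CHR}, continuous dependence in $L^2$ is what preserves a large $L^1$-based norm under further perturbations.

\subsection{Notational Conventions}
We write $\jp{a}=(1+|a|^2)^{1/2}$, $u^\perp=(-u_2,u_1)$ and $\nabla^\perp=(-\partial_y,\partial_x)$. The closures of $\D(\Omega)$ in $L^2$ and $H^1$ are $H$ and $V$. For $u_0\in H$, the system \eqref{NS} has a unique weak solution $S^\nu_tu_0$ in $L^\infty_{\rm loc}H\cap L^2_{\rm loc}V$. It satisfies the energy equality, and $(t,u_0)\mapsto S^\nu_tu_0$ is continuous into $H$; see \cite[Chapter V]{Sohr}. We set
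\[
\M(u)=\sup\Big\{\int_\Omega u\cdot\nabla^\perp\varphi:\ \varphi\in C_c^\infty(\Omega),\ |\varphi|\le1\Big\}.
\]
This equals $\|\curl u\|_{L^1}$ when $\curl u$ is locally integrable. Since $\M$ is lower semicontinuous on $H$, for every compact set $I$ of times
\begin{equation}\label{open}
\{u_0\in H:\ \M(S^\nu_tu_0)>M\text{ for all }t\in I\}\quad\text{is open in }H.
\end{equation}
If $v$ solves \eqref{NS} in $\HH$ with viscosity $\nu$, then
\begin{equation}\label{scaling}
(t,X)\mapsto\frac\gamma r\,v\Big(\frac{\gamma t}{r^2},\frac Xr\Big)
\end{equation}
solves it with viscosity $\gamma\nu$. This scaling multiplies both $\M$ and the $L^2$ norm by $\gamma$.

The construction uses a small parameter $\delta$, and then a much smaller one, $\eps=\sqrt\nu$. We put
\[
T=\exp(\delta^{-7/4}),\qquad \ell=t-\re x,\qquad \kappa(\ell)=\frac1{\jp\ell^2}+\frac1{\jp\ell\log T}+\frac1T .
\]
The letters $C,c$ denote \emph{absolute} constants. The letter $\Lambda$ denotes constants which may depend on $\delta$ and on the Euler flow chosen below, but not on $\eps$. For small $\delta$ and real $x$,
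\begin{equation}\label{kappa}
\int_0^{T+1}\kappa(s-x)\,ds\le10,\qquad \frac1T\le\kappa\le3,\qquad|\kappa'|+|\kappa''|\le C\kappa .
\end{equation}
With $r_0=2^{-10}$, we use the complex domains
\[
N_r=\{(x,y)\in\mathbb C^2:|\im x|<r,\ |y|<r\},\qquad \W=\{(x,y)\in N_{r_0}:y\ne0,\ |\arg y|<r_0\}.
\]
The space $Z_r$ consists of functions $U(t,x)$ which are Lipschitz in $t\in[0,T]$, holomorphic in $|\im x|<r$ and real for real $x$, with finite norm $\sup\jp x^2(|U|+|\partial_tU|)$.

\subsection{Organization of the Paper}
Section \ref{sec2} constructs the building block and proves Theorem \ref{inflation}. Section \ref{sec3} proves Theorem \ref{blowup}. The Prandtl equation is solved in Appendix \ref{appA}, and the stability of the expansion is proved in Appendix \ref{appB}.

\section{Proof of Theorem \ref{inflation}: Norm Inflation}\label{sec2}

\subsection{The Building Block}
The first three subsections prove the following statement.

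\begin{proposition}\label{block}
For every $Q>1$ there are $\nu_*>0$ and $v_0\in\D(\HH)$ such that $\M(v_0)=1$ and $\M(S_t^{\nu_*}v_0)>Q$ for all $t\in[1/Q,Q]$.
\end{proposition}

We use the localization theorem of Marchioro and Pulvirenti \cite{MP}, in the following form. Consider a solution of the planar point vortex system without collisions on $[0,T]$. Replace each initial vortex by a vorticity of one sign, with the same circulation, supported in the concentric disc of radius $\rho$ and bounded by a constant times $\rho^{-2}$. Then, for each $d>0$ and all small $\rho$, the Euler evolution of each piece stays within distance $d$ of its point vortex on $[0,T]$.

Define
\[
A(\ell)=8\,\frac{\ell^2-1}{(\ell^2+1)^2},\qquad\text{so that}\qquad\int_\R A=0,\quad\int_\R A^2=16\pi .
\]

\begin{lemma}\label{euler}
For small $\delta$ there is a smooth Euler flow $u^{(0)}$ on $[0,T]\times\HH$, tangent to the wall, whose vorticity $\omega^{(0)}(t)$ is supported within distance $1/8$ of $(t,1)$ and satisfies $\|\omega^{(0)}(t)\|_{L^1}\le C\delta^{1/2}$. It extends holomorphically to $N_{1/4}$, where
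\begin{equation}\label{eulerbound}
|u^{(0)}|\le C\delta\jp\ell^{-2}.
\end{equation}
The slip velocity $U_0=u_1^{(0)}|_{y=0}$ belongs to $Z_{1/4}$. There is a function $U_*$ with $\int_\R U_*=8\pi\delta^2+O(\delta^3)$ such that, for $|\im x|<1/4$,
\begin{equation}\label{slip}
|U_0-U_*(t-x)|\le C\delta^3\jp\ell^{-2},\qquad|(U_*-\delta A)(t-x)|\le C\delta^2\jp\ell^{-2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $a=\sqrt\delta$. Place point vortices at $(t,1\pm a)$ with circulations
\[
\Gamma_\pm=\pm\frac{4\pi a(1\pm a^3)}{1-a^2+a^4},
\]
together with their mirror images of opposite sign. The four points lie on a vertical line, so their velocities are horizontal. The upper vortex has velocity
\[
\frac1{2\pi}\Big(\frac{\Gamma_+}{2(1+a)}-\frac{\Gamma_-}{2a}+\frac{\Gamma_-}2\Big)=\frac{a(1-a+a^2)+(1-a)(1-a^3)}{1-a^2+a^4}=1.
\]
Changing $a$ to $-a$ gives the same value for the lower one. Hence this is a solution of the point vortex system. Its slip velocity is
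\[
U_*(\ell)=\sum_\pm\frac{\Gamma_\pm}\pi\,\frac{1\pm a}{\ell^2+(1\pm a)^2},\qquad\int_\R U_*=\Gamma_++\Gamma_-=\frac{8\pi\delta^2}{1-\delta+\delta^2}.
\]
The velocity induced by a unit vortex at $(\xi,\eta)$ and its image is
\[
\frac1{4\pi}\nabla^\perp\log\frac{(x-\xi)^2+(y-\eta)^2}{(x-\xi)^2+(y+\eta)^2}.
\]
When $|(\xi,\eta)-(t,1)|\le1/8$, this kernel and its derivatives in $(\xi,\eta)$ are holomorphic and $O(\jp\ell^{-2})$ on $N_{1/4}$. Taylor expansion about $\eta=1$ gives \eqref{eulerbound} for the point vortices, and also the second bound in \eqref{slip}.

Now apply the localization theorem with $d=\delta^3$ to smooth data which are odd in $y$. This changes the velocity on $N_{1/4}$ by $O(\delta^3\jp\ell^{-2})$. The bound on $\partial_tU_0$ follows by integrating the kernel against $\partial_t\omega^{(0)}$.
\end{proof}

\subsection{The Wake}
Write the tangential velocity in the boundary layer as $U(t,x)+q(t,x,Y)$, where $Y=y/\eps$. Prandtl's equation becomes
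\begin{equation}\label{prandtl}
q_t-q_{YY}=F(U,q):=-\Big(Uq+\frac{q^2}2\Big)_x+\Big(YU_x+\int_0^Yq_x\Big)q_Y,\qquad q|_{Y=0}=-U.
\end{equation}
The travelling solution of the linear problem with slip $A(t-x)$ is $\Phi(t-x,Y)$, where
\[
\Phi(\ell,Y)=4\sum_\pm\int_0^\infty k\exp\big(-k\pm ik\ell-Y\sqrt{\pm ik}\,\big)\,dk .
\]
Indeed, $\Phi_\ell=\Phi_{YY}$ and $\Phi(\ell,0)=-A(\ell)$. Rotate the contour through the angle $\pi/8$, in the direction in which $e^{\pm ik\ell}$ decays. For $|\im x|\le1/2$ and $|\arg Y|\le\pi/8$, the exponential in $\Phi(t-x,Y)$ is then at most $\exp(-c|k|\jp\ell-c|Y||k|^{1/2})$. Hence
\begin{equation}\label{Phi}
|\Phi|\le C(\jp\ell+|Y|^2)^{-2},\qquad|\Phi_Y|\le C(\jp\ell+|Y|^2)^{-5/2}.
\end{equation}
We solve \eqref{prandtl} with the initial value
\begin{equation}\label{qin}
q(0,x,Y)=\delta\Phi(-x,Y)e^{-Y^2/T}-\big(U(0,x)-\delta A(-x)\big)e^{-Y^2}.
\end{equation}

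\begin{lemma}\label{prandtllemma}
Let $\delta$ be small, $r\in[2^{-8},1/4]$ and $\|U-U_0\|_{Z_r}\le T^{-3}$. Then \eqref{prandtl}, \eqref{qin} has a solution $q=q[U]$ on $[0,T]$, independent of $r$, which is holomorphic for $|\im x|<r/2$, $|\arg Y|<r/2$. On this set,
\begin{equation}\label{qbounds}
|q|+|Yq_Y|\le C\delta^{1/4}\kappa(\ell),\qquad|q|+|q_Y|+|F(U,q)|\le\Lambda\jp x^{-2}\jp Y^{-10}.
\end{equation}
The maps $U\mapsto q[U]\in L^\infty$ and $U\mapsto G[U]:=\int_0^\infty q[U]\,dY\in Z_{r/2}$ are bounded and Lipschitz on this ball of $Z_r$. For real $x$,
\begin{equation}\label{Fapprox}
\int_0^T\!\!\int_0^\infty Y\,|F(U,q)-\delta^2F(A,\Phi)|\,dY\,dt\le C\delta^{9/4},
\end{equation}
where $A$ and $\Phi$ are evaluated at $t-x$.
\end{lemma}

The proof is in Appendix \ref{appA}. We now measure the wake of $q_0=q[U_0]$.

\begin{lemma}\label{wake}
For small $\delta$ and all $t\in[\sqrt T,T]$, we have $\iint|\partial_Yq_0(t)|\,dx\,dY\ge\frac13\delta^{1/4}$.
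\end{lemma}

\begin{proof}
{\bf The streaming coefficient.} Since $\partial_x=-\partial_\ell$ and $\int_0^Y\Phi_\ell=\Phi_Y-\Phi_Y(\ell,0)$,
\[
F(A,\Phi)=\big(A\Phi+\Phi^2/2\big)_\ell-\big(YA'+\Phi_Y-\Phi_Y(\ell,0)\big)\Phi_Y .
\]
By \eqref{Phi} and Cauchy's estimate, $YF(A,\Phi)$ is integrable in $(\ell,Y)$. The moments $\mu_j=\int_0^\infty Y^j\Phi\,dY$ satisfy $\mu_0'=-\Phi_Y(\ell,0)$ and $\mu_1'=-A$. Multiplying $\Phi_\ell=\Phi_{YY}$ by $Y\Phi$ and integrating gives $\iint Y\Phi_Y^2=\frac12\int A^2$. Therefore
\begin{equation}\label{streaming}
\iint YF(A,\Phi)=2\int A'\mu_1-\iint Y\Phi_Y^2+\int\mu_0'\mu_0=\frac32\int A^2=24\pi .
\end{equation}

\noindent{\bf The size of the wake.} Fix $t\le T$ and a real $x$ with $x\ge\delta^{-2}$ and $L:=t-x\ge\delta^{-2}$. For $s\in[0,t]$ put $\ell=s-x\in[-x,L]$ and
\[
\vartheta(s,Y)=\Big(\frac{2L}{2L-\ell}\Big)^{3/2}\exp\Big(-\frac{Y^2}{4(2L-\ell)}\Big).
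\]
Then $Y\vartheta$ solves the backward heat equation and $0\le\vartheta\le3$. Also $\vartheta\to1$ locally uniformly in $(\ell,Y)$ as $L\to\infty$. Test the equation for $q_0-\delta\Phi$ against $Y\vartheta$:
\[
\Big[\int_0^\infty(q_0-\delta\Phi)Y\vartheta\,dY\Big]_{s=0}^{s=t}
=-\int_0^t(U_0-\delta A)\vartheta(s,0)\,ds+\int_0^t\!\!\int_0^\infty F(U_0,q_0)Y\vartheta\,dY\,ds.
\]
Divide by $\delta^2$ and let $\delta\to0$. All limits below are uniform in the admissible $(t,x)$.

By \eqref{Phi} and \eqref{qin}, the term at $s=0$ is $O(\delta^{-1}T^{-1}\log T+\jp x^{-2})$. The contribution of $\delta\Phi$ at $s=t$ is $O(\delta^{-1}L^{-1})$. Both tend to zero. By Lemma \ref{euler} and dominated convergence, the first term on the right tends to $-8\pi$. By \eqref{Fapprox} and \eqref{streaming}, the second tends to $24\pi$. Thus
\[
\int_0^\infty q_0(t,x,Y)\,Y\vartheta(t,Y)\,dY=(16\pi+o(1))\delta^2 .
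\]
Since $\int_0^\infty Y\vartheta(t,Y)\,dY\le6L$ and $q_0\to0$ as $Y\to\infty$, it follows that
\[
\int_0^\infty|\partial_Yq_0(t,x,Y)|\,dY\ge\sup_Y|q_0(t,x,Y)|\ge\frac{\delta^2}{t-x}.
\]
Integrating over $\delta^{-2}\le x\le t-\delta^{-2}$ gives $\delta^2\log(\delta^2t-1)$. For $t\ge\sqrt T$ this is at least $\frac13\delta^2\log T=\frac13\delta^{1/4}$.
\end{proof}

\subsection{From the Wake to an Exact Solution}
Write $\mathcal N(u)=\partial_tu+u\cdot\nabla u-\eps^2\Delta u$.

\begin{lemma}\label{approx}
Fix a small $\delta$. For all small $\eps$ there is $\ua\in L^\infty(0,T;V)\cap C([0,T];H)$ such that $\mathcal N(\ua)=\mathcal R$ modulo a gradient, with the following properties.
\begin{enumerate}
\item[(a)] The fields $\mathcal R$ and $z=\ua-u^{(0)}$ extend holomorphically to $\W$.
\item[(b)] $\|\mathcal R(t)\|_{L^2(\HH)}\le\Lambda\eps^{5/2}$, and $|\mathcal R|\le\Lambda\eps^2\jp x^{-2}\jp{y/\eps}^{-1}$ on $\W$.
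\item[(c)] On $\W$,
\[
|z|+|y\partial_yz_1|\le C\delta^{1/4}\kappa(\ell),\qquad|z_2|+|yz_1|\le\Lambda\eps,\qquad|\partial_xz|+|\partial_yz_2|\le\Lambda .
\]
At points of $\W\cup\HH$ with $|y|>r_0/8$, we have $|z|+|\nabla z|\le\Lambda\eps$.
\item[(d)] $\M(\ua(0))\le C\delta^{1/2}$. As $\eps\to0$, $\ua(t,x,\eps Y)\to(U_0+q_0,0)$ uniformly for $t\in[0,T]$ and bounded real $(x,Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
{\bf Outer correctors.} For $k=1,2$ we look for $u^{(k)}=\nabla^\perp\Psi_k$ with $\Delta\Psi_k=\omega^{(k)}$, $\Psi_k|_{y=0}=-g_k$, $\omega^{(k)}(0)=0$ and
\begin{equation}\label{outer}
\partial_t\omega^{(k)}+u^{(0)}\cdot\nabla\omega^{(k)}+u^{(k)}\cdot\nabla\omega^{(0)}=
\begin{cases}0,&k=1,\\ \Delta\omega^{(0)}-u^{(1)}\cdot\nabla\omega^{(1)},&k=2.\end{cases}
\end{equation}
Given $g_k\in Z_r$, take $\Psi_k$ to be the Dirichlet potential of $\omega^{(k)}$ minus the Poisson extension of $g_k$. Along the Euler trajectories, \eqref{outer} is then a linear Volterra equation. It can be solved in each $H^n$ among functions supported in $\operatorname{supp}\omega^{(0)}(t)$.

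The Poisson extension of $g\in Z_r$ is $g_+(x+iy)+g_-(x-iy)$, where
\[
g_\pm(\zeta)=\pm\frac1{2\pi i}\int_{\im\xi=\mp3r/4}\frac{g(\xi)}{\xi-\zeta}\,d\xi .
\]
We have $|g_\pm'|+|\partial_tg_\pm'|\le C\|g\|_{Z_r}\jp\zeta^{-2}$ for $|\im\zeta|<r/2$. Hence $u^{(k)}$ is bounded in every $H^n(\HH)$, it is holomorphic and $O(\jp x^{-2})$ on $N_{r/4}$, and $U_k:=u_1^{(k)}|_{y=0}$ belongs to $Z_{r/4}$.

Define successively
\[
g_1=G[U_0],\qquad g_2=\frac{G[U_0+\eps U_1]-G[U_0]}\eps,\qquad g_3=\frac{G[U]-G[U_0+\eps U_1]}{\eps^2},
\]
where $U=U_0+\eps U_1+\eps^2U_2$. By Lemma \ref{prandtllemma}, for small $\eps$ the functions $g_1,U_1,g_2,U_2,g_3$ are bounded by $\Lambda$ in $Z_r$ with $r=2^{-3},2^{-5},2^{-6},2^{-8},2^{-9}$ respectively. Put $q=q[U]$, $G=G[U]=g_1+\eps g_2+\eps^2g_3$ and $\phi=\int_Y^\infty q$. Set
\[
u^{(3)}=-\nabla^\perp(g_3e^{-y^2}),\qquad\uo=\sum_{k=0}^3\eps^ku^{(k)},\qquad b=(q,\eps\phi_x)|_{Y=y/\eps},\qquad\ua=\uo+b .
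\]
Both $\uo$ and $b$ are divergence free, and $\uo=(U,-\eps G_x)=-b$ on the wall. Hence $\ua(t)\in V$; see Lemma \ref{density} below. Property (c) follows from \eqref{qbounds}, Cauchy's estimate in $x$, and $\kappa\ge1/T$. The convergence in (d) follows from the continuity of $U\mapsto q[U]$. By \eqref{Phi} and \eqref{qin},
\[
\M(\ua(0))\le\|\omega^{(0)}(0)\|_{L^1}+\iint|q_Y(0)|\,dx\,dY+\Lambda\eps^2\le C\delta^{1/2}.
\]

\noindent{\bf The outer residual.} We have $\mathcal N(\ua)=\mathcal N(\uo)+I(\uo)$, where
\[
I(v)=\partial_tb-\eps^2\Delta b+(v+b)\cdot\nabla b+b\cdot\nabla v .
\]
Use $u\cdot\nabla u=\nabla|u|^2/2+(\curl u)u^\perp$ and \eqref{outer}. Modulo a gradient,
\[
\mathcal N(\uo-\eps^3u^{(3)})=\sum_{i,j\le2,\ i+j\ge3}\eps^{i+j}\omega^{(j)}(u^{(i)})^\perp-\eps^3\nabla^\perp(\omega^{(1)}+\eps\omega^{(2)}).
\]
The right side vanishes for $y<7/8$ and is $O(\eps^3)$ in $L^2$. The terms containing $u^{(3)}$ are $O(\eps^3)$ in $L^2$ and $O(\eps^3\jp x^{-2})$ on $\W$, since $g_3$ and $\partial_tg_3$ are controlled.

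\medskip\noindent{\bf The inner residual.} Let $\tilde u=(U,-\eps G_x-yU_x)$ and $E=\uo-\tilde u$. On the wall, $E=0$ and $\partial_y\uo_1=\partial_x\uo_2+O(\eps^3)=O(\eps)$. Taylor's formula and $\operatorname{div}E=0$ give, on $\W\cup\HH$,
\[
|E_1|+|\partial_xE_1|+|\partial_yE_2|\le\Lambda\eps^2\jp Y^2,\quad|\partial_yE_1|\le\Lambda\eps\jp Y,\quad|E_2|+|\partial_xE_2|\le\Lambda\eps^3\jp Y^3 .
\]
By \eqref{qbounds}, $I(\uo)-I(\tilde u)=E\cdot\nabla b+b\cdot\nabla E$ is bounded by $\Lambda\eps^2\jp x^{-2}\jp Y^{-6}$.

Since $\phi_x-G_x=-\int_0^Yq_x$, equation \eqref{prandtl} gives $I(\tilde u)=(-\eps^2q_{xx},\eps K)$, where
\[
K=\int_Y^\infty F_x-\eps^2\phi_{xxx}+(U+q)\phi_{xx}+\Big(YU_x+\int_0^Yq_x\Big)q_x-(G_{xx}+YU_{xx})q-U_x\phi_x .
\]
We have $|K|+|K_x|\le\Lambda\jp x^{-2}\jp Y^{-9}$, and
\[
I(\tilde u)+\nabla\Big(\eps^2\int_Y^\infty K\Big)=\eps^2\Big(-q_{xx}+\int_Y^\infty K_x,\ 0\Big).
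\]
This proves (a) and (b). The equation bounds $\partial_t\ua$ in $L^2(0,T;V')$, so $\ua\in C([0,T];H)$.
\end{proof}

\begin{lemma}\label{stability}
If $\delta$ is small, then for all sufficiently small $\eps$,
\[
\sup_{0\le t\le T}\big\|S_t^{\eps^2}\ua(0)-\ua(t)\big\|_{L^2}\le\Lambda\eps^{5/2}.
\]
\end{lemma}

The proof is in Appendix \ref{appB}. We also need an elementary approximation.

\begin{lemma}\label{density}
Let $v\in L^2(\R^2)$ be divergence free and vanish for $y<0$. Then there are $v_n\in\D(\HH)$ converging to $v$ in $L^2$. They converge in $H^1$ if $v\in H^1(\R^2)$, and in $\mathcal X$ if $\curl v\in L^1(\R^2)$.
\end{lemma}

\begin{proof}
Write $v=\nabla^\perp\psi$ with $\psi=0$ for $y<0$. On the annulus $\mathcal A_R=\{R<|X|<2R\}$, Poincar\'e's inequality gives $\|\psi\|_{L^2(\mathcal A_R)}\le CR\|v\|_{L^2(\mathcal A_R)}$. Cut $\psi$ off across $\mathcal A_R$. The terms in which a derivative falls on the cutoff are $O(\|v\|_{L^2(\mathcal A_R)})$ in each of the three norms. Now translate upward and mollify.
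\end{proof}

\begin{proof}[Proof of Proposition \ref{block}]
Let $u^\eps(t)=S_t^{\eps^2}\ua(0)$. Suppose that $\eps\to0$ and $t_\eps\to t$ in $[\sqrt T,T]$. For $\varphi\in C_c^\infty(\HH)$, the field $\nabla^\perp[\varphi(x,y/\eps)]$ has $L^2$ norm $O(\eps^{-1/2})$. Lemmas \ref{approx}(d) and \ref{stability} give
\[
\int u^\eps(t_\eps)\cdot\nabla^\perp[\varphi(x,y/\eps)]\longrightarrow-\iint(U_0+q_0)(t)\,\varphi_Y=\iint\varphi\,\partial_Yq_0(t).
\]
By Lemma \ref{wake}, we may fix $\eps$ so that $\M(u^\eps(t))>\frac14\delta^{1/4}$ on $[\sqrt T,T]$. On the other hand, $\M(u^\eps(0))\le C\delta^{1/2}$.

By \eqref{open} and Lemma \ref{density}, both inequalities persist for some datum in $\D(\HH)$. Use \eqref{scaling} to make its total vorticity $1$ and to move the time interval to $[T^{-1/4},T^{1/4}]$. On that interval the total vorticity exceeds $c\delta^{-1/4}$. It remains to take $\delta$ small in terms of $Q$.
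\end{proof}

\subsection{Superposing Many Blocks}
We show that well-separated copies of the building block evolve independently. All fields are extended by zero outside their domains.

\begin{lemma}\label{compact}
Let $\Omega_n$ be domains which eventually contain each compact subset of $\HH$ and eventually avoid each compact subset of $\{y<0\}$. Let $u_n$ be Leray solutions in $\Omega_n$ with viscosity $\nu_*$. Suppose that $u_n(0)\rightharpoonup v_0\in\D(\HH)$ in $L^2(\R^2)$. Then $u_n(s_n)\rightharpoonup S_s^{\nu_*}v_0$ whenever $s_n\to s$.
\end{lemma}

\begin{proof}
On bounded time intervals, the energy equality bounds $u_n$ in $L^\infty L^2\cap L^2H^1(\R^2)$. By the equation, $\int u_n(t)\cdot\varphi$ is equicontinuous in $t$ for each $\varphi\in\D(\HH)$. Every weak limit of a sequence $u_n(t_n)$ is divergence free and vanishes for $y<0$. By Lemma \ref{density}, it is determined by its pairings with $\D(\HH)$.

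Along a subsequence, therefore, $u_n(t_n)\rightharpoonup u(t)$ whenever $t_n\to t$. With the $L^2H^1$ bound, this gives strong convergence in $L^2_{\rm loc}$ of space-time. The limit belongs to $L^\infty H\cap L^2V$ by Lemma \ref{density}, and it solves \eqref{NS} in $\HH$. Uniqueness identifies it.
\end{proof}

Fix $Q,\nu_*,v_0$ from Proposition \ref{block}. Also fix $\bar u_0\in\D(\Omega)$, $J\in\mathbb N$ and $\gamma>0$. Choose scales $r_n$ and points $p_{j,n}\in\partial\Omega$, $1\le j\le J$, in one of two ways:
\begin{enumerate}
\item[(A)] the points are distinct and independent of $n$, and $r_n\to0$;
\item[(B)] $\Omega=\HH$, $p_{j,n}=(jn,0)$, and $r_n=r$ is fixed.
\end{enumerate}
Let $O_j$ be the rotation taking $(0,1)$ to the inward normal at $p_{j,n}$. Set
\[
u_{0,n}(X)=\bar u_0(X)+\frac\gamma{r_n}\sum_{j=1}^JO_j\,v_0\Big(\frac{O_j^{-1}(X-p_{j,n})}{r_n}\Big).
\]
For large $n$ the summands have disjoint compact supports in $\Omega$, so
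\begin{equation}\label{cost}
\|\curl(u_{0,n}-\bar u_0)\|_{L^1}=J\gamma,\qquad\|u_{0,n}-\bar u_0\|_{L^2}=\sqrt J\,\gamma\|v_0\|_{L^2}.
\end{equation}

\begin{lemma}\label{many}
For all large $n$, we have $\M(S_t^{\gamma\nu_*}u_{0,n})>J\gamma Q$ whenever $\gamma t/r_n^2\in[1/Q,Q]$.
\end{lemma}

\begin{proof}
Suppose that the inequality fails along a subsequence, at times $t_n$ with $\gamma t_n/r_n^2\to s\in[1/Q,Q]$. Choose $\varphi\in C_c^\infty(\HH)$ with $|\varphi|\le1$ and $Q':=\int S_s^{\nu_*}v_0\cdot\nabla^\perp\varphi>Q$.

Fix $j$, and undo the translation by $p_{j,n}$, the rotation $O_j$ and the scaling \eqref{scaling}. The resulting domains satisfy the hypothesis of Lemma \ref{compact}. The resulting data are bounded in $L^2$ and eventually equal $v_0$ on each bounded set. Hence
\[
\int S_{t_n}^{\gamma\nu_*}u_{0,n}\cdot\nabla^\perp\Big[\varphi\Big(\frac{O_j^{-1}(X-p_{j,n})}{r_n}\Big)\Big]\,dX\longrightarrow\gamma Q'.
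\]
For large $n$ these $J$ test functions have disjoint supports, so their sum is admissible in the definition of $\M$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{inflation}}
Choose $Q>\max(1,2M/\eta)$ and take $\nu_*,v_0$ from Proposition \ref{block}. Put $\gamma=\eta/(2J)$. Choose $J$ so large that $\gamma\nu_*<\eta$ and $\sqrt J\gamma\|v_0\|_{L^2}<\eta/2$. Use placement (A), with $n$ so large that Lemma \ref{many} applies and $t=r_n^2/\gamma<\eta$. By \eqref{cost}, the datum $u_{0,n}$ and the viscosity $\gamma\nu_*$ have the required properties.

For \eqref{superlinear}, take any $Q>1$ and put $\bar u_0=0$, $\gamma=\nu/\nu_*$ and $J=\lfloor R/\gamma\rfloor$. By Lemma \ref{many}, the lower limit in \eqref{superlinear} is at least $Q$. \qed

\section{Proof of Theorem \ref{blowup}: Blow-Up in the Inviscid Limit}\label{sec3}
In each case we apply Baire's theorem in a completion of $\D(\Omega)$ which embeds continuously in $H$. The sets $\mathcal G_m$ below are open by \eqref{open}. To prove that they are dense, it suffices to approximate each $\bar u_0\in\D(\Omega)$.

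\subsection{Arbitrarily Short Times}
Let $\mathcal G_m$ be the set of $u_0\in\mathcal X(\Omega)$ such that $\M(S^\nu_tu_0)>m$ for some $\nu,t\in(0,1/m)$. It is dense by Theorem \ref{inflation}. By lower semicontinuity in time, this strict inequality holds on an interval around $t$. Hence every element of $\bigcap_m\mathcal G_m$ satisfies (i).

\subsection{Every Positive Time}
Complete $\D(\HH)$ under the norm of $\mathcal X\cap L^\infty$ and the $C^k$ seminorms on compact subsets of $\overline\HH$. Let $\mathcal G_m$ be the set of $u_0$ such that, for some $\nu<1/m$,
\[
\M(S^\nu_tu_0)>m\quad\text{for all }t\in[1/m,m].
\]
Given $\bar u_0$ and $\eta>0$, take $Q>\max(m,m/\eta)$, $\gamma=\eta/J$, and placement (B) with $r=\sqrt\gamma$. By Lemma \ref{many}, $u_{0,n}\in\mathcal G_m$ when first $J$ and then $n$ are large.

The perturbation has total vorticity $\eta$. Its $L^2$ and $L^\infty$ norms are $\eta J^{-1/2}\|v_0\|_{L^2}$ and $\sqrt{\eta/J}\,\|v_0\|_{L^\infty}$, which are small for large $J$. For large $n$ it vanishes on any given compact set. Thus $\mathcal G_m$ is dense, and the dense set $\bigcap_m\mathcal G_m$ gives (ii).

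\subsection{Data with Bounded Derivatives}
Complete $\D(\HH)$ under the norms $\|u\|_{H^k}+\|\curl u\|_{W^{k,1}}$, $k\ge0$. Let $\mathcal G_m$ be the set of $u_0$ such that $\M(S^\nu_tu_0)>m$ for some $\nu<1/m$ and $t>0$. Choose $Q$, $J$ and $\gamma$ as in the preceding subsection, and use placement (B) with $r$ large. The norms \eqref{cost} do not depend on $r$, and each further derivative gains a factor $r^{-1}$. Hence $\mathcal G_m$ is dense, and (iii) follows. \qed

\appendix
\section{Estimates for the Prandtl Equation}\label{appA}
We prove Lemma \ref{prandtllemma}. For a function of $Y>0$, set
\[
[f]'=\jp\ell\|f\|_{L^\infty}+\|Yf\|_{L^1},\qquad[f]=[f]_{t,x}=[f]'+T^{-3}\jp x^2\|(1+Y^2/T)^5f\|_{L^\infty}.
\]
Then $[fg]\le\|f\|_{L^\infty}[g]$, and the norms at points $x$ within unit distance are comparable.

For $f$ holomorphic in a sector we write $f^\theta(Y)=f(e^\theta Y)$, with $\theta$ complex and $Y>0$. Thus $\partial_\theta$ represents $Y\partial_Y$. All norms below are applied to $f^\theta$, and $\partial$ stands for $(\partial_x,\partial_\theta)$.

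\medskip\noindent{\bf The heat semigroup.} In these variables the Dirichlet heat semigroup is $\mathcal H_s=\exp(se^{-2\theta}\partial_Y^2)$. This holds for real $\theta$ by scaling, and then for complex $\theta$ by continuation. For $|\theta|<1/2$ its kernel is holomorphic in $\theta$ and bounded by
\[
Cs^{-1/2}e^{-c(Y-Y')^2/s}\min(1,YY'/s).
\]
It is therefore bounded on $L^\infty$, on $L^1(Y\,dY)$ and, for $s\le T$, in the weighted supremum norm. Also $\|\mathcal H_sf\|_{L^\infty}\le Cs^{-1}\|Yf\|_{L^1}$. If $\jp{t-\re x}>2\jp{s-\re x}$, then $t-s\ge\frac12\jp{t-\re x}$. Together these facts give
\begin{equation}\label{heat}
[\mathcal H_{t-s}f]_{t,x}\le C[f]_{s,x},\qquad0\le s\le t\le T.
\end{equation}
The same bound holds for $\partial_\theta\mathcal H_{t-s}$ when $|\theta|<1/4$.

\medskip\noindent{\bf The linear solution.} Let $q^L$ solve the heat equation with boundary value $-U$ and initial value \eqref{qin}. Take $|\im x|<r$ and $|\theta|<r$. By \eqref{slip} and the hypothesis, $\tilde U=U-\delta A(t-x)$ satisfies $|\tilde U|\le C\delta^2\jp\ell^{-2}$. We have
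\[
q^L-\delta\Phi=\mathcal H_t\big(q(0)-\delta\Phi(-x,\cdot)\big)-\int_0^tk(s,e^\theta Y)\tilde U(t-s,x)\,ds,\qquad k(s,Y)=\frac{Ye^{-Y^2/4s}}{2\sqrt\pi s^{3/2}} .
\]
By \eqref{Phi}, the argument of $\mathcal H_t$ has $[\,\cdot\,]'\le C(\delta T^{-1}\log T+\delta^2)\le C\delta^2$. The kernel satisfies $\int|k|\,ds\le C$, $|k|\le C/s$ and $\int Y|k|\,dY\le C$. Splitting the integral at $s=\jp\ell/2$ gives
\begin{equation}\label{linear1}
[q^L-\delta\Phi]'\le C\delta^2 .
\end{equation}
Representing $q^L$ directly by its initial and boundary values gives $|q^L|\le C\delta T^2\jp x^{-2}e^{-cY^2/T}$. With \eqref{Phi}, we conclude that
\begin{equation}\label{linear2}
[q^L]\le Cm(\ell),\qquad m(\ell):=\delta\jp\ell^{-1}+\delta^2 .
\end{equation}
By Cauchy's estimate, \eqref{linear1} and \eqref{linear2} also hold for derivatives of order at most two when $|\im x|,|\theta|<3r/4$. Since $\delta^2\log T=\delta^{1/4}$, for $R\ge1$ we have
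\begin{equation}\label{weights}
\frac{m+R\delta^2}{\jp\ell}\le CR\delta^{1/4}\kappa,\qquad\frac{(m+R\delta^2)^2}{\jp\ell}\le C\delta^2(1+R^2\delta^{1/4})\kappa .
\end{equation}

\noindent{\bf The fixed point.} Put
\[
d(t,x,\theta)=\frac{3r}4-\frac r{100}\int_0^t\kappa(s-\re x)\,ds-\max(|\im x|,|\theta|).
\]
Consider the Banach space of functions $p(t,x,Y)$, measurable in $t$, for which $p^\theta$ is holomorphic in $(x,\theta)$ on $\{d>0\}$ and
\[
\tn p=\sup_{d>0}\Big(\sum_{|\alpha|\le1}[\partial^\alpha p]+d^{1/2}\sum_{|\alpha|=2}[\partial^\alpha p]\Big)<\infty .
\]
We look for $q=q^L+p$, where
\begin{equation}\label{fixedp}
p(t)=\int_0^t\mathcal H_{t-s}F(U,q^L+p)(s)\,ds .
\end{equation}

Suppose that a source $f$ satisfies $[f]+d^{1/2}[\partial f]\le\beta\kappa$. By \eqref{kappa}, the polydisc of radius $d/4$ about $(x,\theta)$ lies in the region where $d$ keeps at least half of its value. By \eqref{heat} and Cauchy's estimate, the derivatives of $\mathcal H_{t-s}f(s)$ of order at most one are bounded by $C\beta\kappa\,d(s)^{-1/2}$. Those of order two are bounded by $C\beta\kappa\,d(s)^{-3/2}$. Since $\partial_sd=-r\kappa/100$, integration gives
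\begin{equation}\label{duhamel}
\tn{\int_0^t\mathcal H_{t-s}f(s)\,ds}\le C\beta .
\end{equation}

Next,
\[
F(U,q)=-(U+q)q_x-U_xq+\Big(U_x+\frac1Y\int_0^Yq_x\Big)q_\theta .
\]
Estimate the first factor of each product in $L^\infty$ and the second in $[\,\cdot\,]$. Each term of $\partial F$ contains at most one second derivative of $q$. If $\tn p\le R\delta^2$, then
\[
[F]+d^{1/2}[\partial F]\le C(m+R\delta^2)^2\jp\ell^{-1}.
\]
For two such functions $p,\tilde p$, the difference of the sources is bounded in the same sense by $C(m+R\delta^2)\jp\ell^{-1}\tn{p-\tilde p}$. Choose an absolute constant $R$ large, and then $\delta$ small. By \eqref{weights} and \eqref{duhamel}, the right side of \eqref{fixedp} is a contraction of the ball $\tn p\le R\delta^2$. Its iterates starting from zero are real for real arguments and do not depend on $r$.

If $U$ changes by $\eta$ in $Z_r$, then $q^L$ and its derivatives change by at most $\Lambda\eta$ in $[\,\cdot\,]$. Since $\kappa\ge1/T$, the same estimates show that $p$ changes by at most $\Lambda\eta$ in $\tn\cdot$.

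\medskip\noindent{\bf Conclusions.} For $|\im x|,|\theta|<r/2$ we have $d\ge r/10$. Hence \eqref{linear2} and \eqref{weights} give \eqref{qbounds}, except for the bound on $q_Y$ when $|Y|\le1$.

For that bound, note that $q+Ue^{-Y^2}$ vanishes at $Y=0$ and solves the heat equation with source $F+(\partial_t-\partial_Y^2)(Ue^{-Y^2})$. This source and the initial $Y$-derivative are bounded by $\Lambda\jp x^{-2}$. Odd reflection and $\|\partial_Y\mathcal H_s\|_{L^\infty\to L^\infty}\le Cs^{-1/2}$ give $|q_Y|\le\Lambda\jp x^{-2}$. The same argument applies to differences. The assertions about $G$ now follow from
\[
\partial_tG=-q_Y|_{Y=0}+\int_0^\infty F\,dY .
\]

Finally, $q-\delta\Phi$ and its first derivatives have $[\,\cdot\,]'\le C\delta^2$. Since $F$ is quadratic,
\[
\|Y(F(U,q)-\delta^2F(A,\Phi))\|_{L^1}\le C\delta^2m\jp\ell^{-1}\le C\delta^{9/4}\kappa .
\]
Integrating in time and using \eqref{kappa} gives \eqref{Fapprox}. \qed

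\section{Long-Time Stability of the Expansion}\label{appB}
We prove Lemma \ref{stability}. We construct the difference $w$ between the exact and approximate solutions by solving
\begin{equation}\label{weq}
\partial_tw+u^{(0)}\cdot\nabla w-\eps^2\Delta w+\nabla p=-\mathcal R-\mathcal Kw-w\cdot\nabla w,\qquad w(0)=0,
\end{equation}
with $w(t)\in V$. Here
\[
\mathcal Kw=w\cdot\nabla u^{(0)}+z\cdot\nabla w+w\cdot\nabla z .
\]
We write $\|\cdot\|_p$ for the norm of $L^p(\HH)$.

\subsection{Complex Lagrangian Coordinates}
Let $X_t$ be the flow of $u^{(0)}$. It preserves area, and its derivatives and those of its inverse are bounded by $\Lambda$. By \eqref{eulerbound}, a complex trajectory starting in $N_{1/8}$ moves by at most $C\delta$ during $[0,T]$. Thus $X_t$ is holomorphic there. It also preserves $\{y=0\}$. Cauchy's estimate gives, on $N_{1/16}$,
\begin{equation}\label{flow}
\|X_t-\mathrm{id}\|_{C^2}\le C\delta,\qquad|X_{t,2}-y|+|\partial_xX_{t,2}|\le C\delta|y| .
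\end{equation}

Fix a smooth $\chi:[0,\infty)\to[0,1]$ which equals $1$ on $[0,r_0/4]$ and $0$ on $[r_0/2,\infty)$. Let $\sigma>0$ be a small absolute constant, chosen below, and assume $\delta\le\sigma$. For $\tau\in[0,T+1]$ put
\[
\kappa_s(x)=\kappa(s-x),\qquad\sigma_\tau(x)=\sigma\Big(1-\frac1{20}\int_0^\tau\kappa_s(x)\,ds\Big)\in[\sigma/2,\sigma],
\]
\[
B_\tau=\Big\{h\in C_b^2(\R;\mathbb C):\ \max_{k\le2}\ \sup_x|h^{(k)}(x)|/\sigma_\tau(x)<1\Big\}.
\]
These open balls decrease as $\tau$ increases. For $h\in B_0$ define
\[
\Theta=\Theta_{t,h}(x,y)=X_t\big(x+h(x)\chi(y),\,y\big),\qquad\mathsf j=\det D\Theta=1+h'\chi,\qquad\Pi=\Pi_t=\mathsf j^{-1}D\Theta .
\]
For $y\ge r_0/2$, $\Theta$ is the real map $X_t$. It sends $\{0<y<r_0/2\}$ into $\W$, and on that strip
\begin{equation}\label{nearid}
|D\Theta-I|+|\Pi-I|+|\nabla\Pi|\le C\sigma,
\end{equation}
with $C$ independent of $\sigma$. For real $h$, $\Theta$ is a diffeomorphism of $\HH$. The Piola transform $W\mapsto(\Pi W)\circ\Theta^{-1}$ then takes $\nabla^\perp\psi$ to $\nabla^\perp(\psi\circ\Theta^{-1})$, and it is an isomorphism of both $H$ and $V$.

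Call a field $f$ \emph{$\tau$-analytic at time $t$}, in $L^p$ or $H^1$, if the map $h\mapsto f\circ\Theta_{t,h}$ extends from real $h$ to a bounded holomorphic map from $B_\tau$ into that space. The extension $f_h$ is unique, and identities valid for real $h$ persist for complex $h$. In particular, $(Df)_h=Df_h\,(D\Theta)^{-1}$, and $\Pi^{-1}f_h$ lies in the complexification of $V$ when $f\in V$. The fields $\nabla u^{(0)}$, $z$, $\nabla z$ and $\mathcal R$ are holomorphic on $\W$, so their extensions are obtained by composing with $\Theta$. Lemma \ref{approx}(b) gives
\begin{equation}\label{Rh}
\|\mathcal R_h\|_2\le\Lambda\eps^{5/2},\qquad h\in B_0.
\end{equation}

For $s<\tau$ put $d(s,\tau)=\min(1,\tau-s)$ and $\tau'=s+d(s,\tau)/2$. If $f$ is $\tau'$-analytic in $H^1$ at some time, then
\begin{equation}\label{cauchy}
\sup_{h\in B_\tau}\|\kappa_s\chi\,\partial_xf_h\|_2\le\frac C{d(s,\tau)}\sup_{h\in B_{\tau'}}\|f_h\|_2 .
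\end{equation}
Indeed, \eqref{kappa} gives $\sigma_{\tau'}-\sigma_\tau\ge c\,d(s,\tau)\kappa_s$. Hence $h+\zeta\kappa_s\in B_{\tau'}$ for $h\in B_\tau$ and complex $|\zeta|\le c\,d(s,\tau)$. The derivative of $f_{h+\zeta\kappa_s}$ at $\zeta=0$ is $\mathsf j^{-1}\kappa_s\chi\,\partial_xf_h$, so \eqref{cauchy} is Cauchy's estimate.

\subsection{The Linear Evolution}
Let $\mathcal L(t,s)f$ be the solution at time $t$ of \eqref{weq} with zero right side, whose value at time $s$ is the Leray projection of $f$.

\begin{lemma}\label{propagator}
For $0\le s<t\le T$ there are operators $\mathcal L_h(t,s)$, holomorphic in $h\in B_0$, such that
\[
(\mathcal L(t,s)f)\circ\Theta_{t,h}=\mathcal L_h(t,s)(f\circ\Theta_{s,h})\qquad\text{for real }h.
\]
For $\eps\le1$ they satisfy
\begin{align}
\|\mathcal L_hf\|_2&\le Ce^{\Lambda(t-s)}\|f\|_2,\qquad\eps\|\nabla\mathcal L_hf\|_2\le\Lambda(t-s)^{-1/2}\|f\|_2,\label{L2}\\
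\|\mathcal L_hf\|_2&+\eps(t-s)^{1/2}\|\nabla\mathcal L_hf\|_2\le\Lambda\eps^{-1/2}(t-s)^{-1/4}\|f\|_{4/3}.\label{L43}
\end{align}
\end{lemma}

\begin{proof}
{\bf The transformed equation.} Give $V$ the norm $\|W\|_V^2=\|W\|_2^2+\eps^2\|\nabla W\|_2^2$. Let $h$ be real, and write the solution as $(\Pi W)\circ\Theta^{-1}$. Test the equation against $(\Pi\bar\varphi)\circ\Theta^{-1}$, where $\varphi\in V$ is fixed. Since $\partial_t\Theta=u^{(0)}\circ\Theta$, we obtain
\begin{equation}\label{forms}
\frac d{dt}\mathsf m_t(W,\varphi)+\mathsf a_t(W,\varphi)=\mathsf n_t(W,\varphi),
\end{equation}
where
\begin{gather*}
\mathsf m_t(W,\varphi)=\int\mathsf j\,\Pi W\cdot\Pi\bar\varphi,\qquad\mathsf n_t(W,\varphi)=\mathsf m_t(W,\varphi)+\int\mathsf j\,\Pi W\cdot(\partial_t\Pi)\bar\varphi,\\
\mathsf a_t(W,\varphi)=\mathsf m_t(W,\varphi)+\eps^2\int\mathsf j\,\big(D(\Pi W)(D\Theta)^{-1}\big):\big(D(\Pi\bar\varphi)(D\Theta)^{-1}\big).
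\end{gather*}
If $f$ now denotes the datum composed with $\Theta_{s,h}$, the initial condition is
\[
\mathsf m_s(W(s),\varphi)=g(\varphi):=\int\mathsf j\,f\cdot\Pi_s\bar\varphi .
\]
These expressions are holomorphic in $h\in B_0$. The forms $\mathsf m_t,\mathsf n_t$ are bounded on $H$, and $\mathsf a_t$ is bounded on $V$. The forms $\mathsf m_t$ and $\mathsf a_t$ are Lipschitz in $t$ on these spaces. All these constants are at most $\Lambda$. We identify a form with the corresponding operator into $V'$.

\medskip\noindent{\bf Frozen coefficients.} Let $h$ be complex and $\varphi=W$. For $y\ge r_0/2$, the integrands of $\mathsf m_t$ and $\mathsf a_t$ are nonnegative. For $y<r_0/2$, by \eqref{nearid}, they equal $(1+O(\sigma))|W|^2$ and $(1+O(\sigma))(|W|^2+\eps^2|\nabla W|^2)$. Fix $\sigma$ so small that both quadratic forms have argument at most $\pi/8$ in modulus. For $|\arg\zeta|\le5\pi/8$, it follows that
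\[
|\zeta\mathsf m_t(W,W)+\mathsf a_t(W,W)|\ge c|\zeta|\,\|\Pi_tW\|_2^2+\Lambda^{-1}\|W\|_V^2 .
\]
By the Lax--Milgram theorem, $\zeta\mathsf m_t+\mathsf a_t$ is invertible. Suppose that
\begin{equation}\label{alpha}
|g(\varphi)|\le\beta\|\varphi\|_2^{1-\alpha}\|\varphi\|_V^\alpha,\qquad0\le\alpha\le1 .
\end{equation}
Then $W=(\zeta\mathsf m_t+\mathsf a_t)^{-1}g$ satisfies $|\zeta|^{1/2}\|W\|_2+\|W\|_V\le\Lambda\beta|\zeta|^{(\alpha-1)/2}$. Define
\[
\mathsf E_t(\rho)=\frac1{2\pi i}\int e^{\zeta\rho}(\zeta\mathsf m_t+\mathsf a_t)^{-1}\,d\zeta,
\]
over the rays $\arg\zeta=\pm5\pi/8$ joined by an arc of radius $1/\rho$. We obtain
\begin{equation}\label{Ebound}
\|\mathsf E_t(\rho)g\|_2+\rho^{1/2}\|\mathsf E_t(\rho)g\|_V\le\Lambda\beta\rho^{-\alpha/2},
\end{equation}
and the same bound for $\rho\,\mathsf E_t'(\rho)g$. If $|g(\varphi)|\le\beta\|\Pi_t\varphi\|_2$, the coercivity estimate gives
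\begin{equation}\label{Esharp}
\|\Pi_t\mathsf E_t(\rho)g\|_2\le C\beta
\end{equation}
with an absolute constant. Moreover, $\mathsf E_t(\rho)\mathsf m_t$ is a strongly continuous analytic semigroup on $H$, and $\mathsf E_t'\mathsf m_t+\mathsf E_t\mathsf a_t=0$ on $V$.

\medskip\noindent{\bf The Volterra equation.} For real $h$, differentiate $\mathsf E_t(t-\rho)\mathsf m_\rho W(\rho)$ in $\rho$ and use \eqref{forms}. This gives
\begin{equation}\label{volterra}
W(t)=\mathsf E_t(t-s)g+\int_s^t\mathsf K(t,\rho)W(\rho)\,d\rho,
\end{equation}
where
\[
\mathsf K(t,\rho)=\mathsf E_t(t-\rho)(\mathsf n_\rho+\mathsf a_t-\mathsf a_\rho)+\mathsf E_t'(t-\rho)(\mathsf m_t-\mathsf m_\rho).
\]
By \eqref{Ebound} and the Lipschitz bounds, for all $h\in B_0$,
\[
\|\mathsf K(t,\rho)W\|_2+(t-\rho)^{1/2}\|\mathsf K(t,\rho)W\|_V\le\Lambda\|W\|_V .
\]
Assume \eqref{alpha} with $\alpha<1$. The Neumann series for \eqref{volterra} then converges uniformly in $h\in B_0$. It gives the unique solution in $L^1(s,T;V)$, which is holomorphic in $h$ and satisfies
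\[
\|W(t)\|_V\le\Lambda\beta(t-s)^{-(1+\alpha)/2},\qquad\|W(t)-\mathsf E_t(t-s)g\|_2\le\Lambda\beta(t-s)^{(1-\alpha)/2}.
\]

Set $\mathcal L_h(t,s)f=\Pi_tW(t)$. For $f\in L^2$, take $\alpha=0$ and note that
\[
|g(\varphi)|\le C(1+\Lambda(t-s))\|f\|_2\|\Pi_t\varphi\|_2.
\]
With \eqref{Esharp}, this gives $\|\mathcal L_hf\|_2\le(C+\Lambda\sqrt{t-s})\|f\|_2$, and \eqref{L2} follows. For $f\in L^{4/3}$, Ladyzhenskaya's inequality gives \eqref{alpha} with $\alpha=1/2$ and $\beta=\Lambda\eps^{-1/2}\|f\|_{4/3}$. This proves \eqref{L43}, and extends $\mathcal L(t,s)$ to $L^{4/3}$ by density.
\end{proof}

\subsection{Proof of Lemma \ref{stability}}
For $w\in V$ which is $\tau$-analytic in $H^1$ at time $t$, set
\[
P_\tau(w)=\sup_{h\in B_\tau}\big(\|w_h\|_2+\eps\|\nabla w_h\|_2\big),\qquad P'_{t,\tau}(w)=\sup_{h\in B_\tau}\|\kappa_t\chi\,\partial_xw_h\|_2 .
\]

\noindent{\bf The source terms.} We claim that, for $h\in B_\tau$,
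\begin{equation}\label{source}
\|(\mathcal Kw)_h\|_2\le C\delta^{1/4}P'_{t,\tau}(w)+\Lambda P_\tau(w),\qquad\|(w\cdot\nabla w)_h\|_{4/3}\le\Lambda\eps^{-3/2}P_\tau(w)^2 .
\end{equation}
The second bound follows from the H\"older and Ladyzhenskaya inequalities. For the first, consider $y\ge r_0/4$. There $|\Theta_2|>r_0/8$, so Lemma \ref{approx}(c) gives the bound $\Lambda P_\tau(w)$.

Now let $y<r_0/4$, where $\chi=1$. Here $|\Theta_2|$ is comparable to $y$, and $\kappa(t-\re\Theta_1)$ is comparable to $\kappa_t(x)$. By \eqref{flow}, $|\partial_x\Theta_2|\le Cy$. We have $(z\cdot\nabla w)_h=((D\Theta)^{-1}z_h)\cdot\nabla w_h$. By Lemma \ref{approx}(c), the first component of $(D\Theta)^{-1}z_h$ is at most $C\delta^{1/4}\kappa_t$. The second is at most $C(y|z_{h,1}|+|z_{h,2}|)\le\Lambda\eps$. This bounds the transport term.

All remaining coefficients are bounded by $\Lambda$, except in the term
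\[
|(w_2\,\partial_yz_1)_h|\le C\delta^{1/4}\kappa_t\,|w_{h,2}|/y .
\]
The field $W=\Pi^{-1}w_h$ is divergence free and vanishes on the wall, and $|w_{h,2}|\le C(y|W_1|+|W_2|)$. For almost every $x$, Hardy's inequality gives
\[
\|W_2/y\|_{L^2(0,r_0/4)}\le2\|\partial_xW_1\|_{L^2(0,r_0/4)}.
\]
Since $|\partial_xW_1|\le C(|\partial_xw_h|+|w_h|)$, this proves \eqref{source}.

\medskip\noindent{\bf The contraction.} Consider the Banach space of measurable maps $w:[0,T]\to V$ such that $w(t)$ is $\tau$-analytic in $H^1$ at time $t$ for all $\tau\in(t,T+1]$, with finite norm
\[
\tn w=\sup_{0\le t\le T}\ \sup_{t<\tau\le T+1}e^{-\lambda t}\Big(P_\tau(w(t))+d(t,\tau)^{1/4}P'_{t,\tau}(w(t))\Big).
\]
Here $\lambda\ge1$ will be large, independently of $\eps$. Define
\[
\mathcal Tw(t)=-\int_0^t\mathcal L(t,s)\big(\mathcal R+\mathcal Kw+w\cdot\nabla w\big)(s)\,ds .
\]

Let $\mathcal T_1w$ be the part coming from $\mathcal Kw$. By \eqref{L2}, \eqref{source} and $d(s,\tau)\ge\min(1,t-s)$,
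\[
e^{-\lambda t}P_\tau(\mathcal T_1w(t))\le\Lambda\tn w\int_0^te^{-\lambda(t-s)}(t-s)^{-1/2}d(s,\tau)^{-1/4}\,ds\le\Lambda\lambda^{-1/4}\tn w .
\]
For the second part of the norm, use $\kappa_t\le e^{C(t-s)}\kappa_s$ and apply \eqref{cauchy} to $\mathcal L(t,s)\mathcal Kw(s)$. Then apply \eqref{L2} and \eqref{source} on $B_{\tau'}$, noting that $d(s,\tau')=d(s,\tau)/2$. This gives
\[
e^{-\lambda t}P'_{t,\tau}(\mathcal T_1w(t))\le\tn w\int_0^te^{(\Lambda-\lambda)(t-s)}\Big(\frac{C\delta^{1/4}}{d(s,\tau)^{5/4}}+\frac\Lambda{d(s,\tau)}\Big)ds .
\]
We have
\[
\int_0^te^{-(t-s)}d(s,\tau)^{-5/4}\,ds\le Cd(t,\tau)^{-1/4},\qquad d(s,\tau)\ge d(t,\tau)^{1/4}\min(1,t-s)^{3/4}.
\]
Hence, for all large $\lambda$,
\[
\tn{\mathcal T_1w}\le(C\delta^{1/4}+\Lambda\lambda^{-1/4})\tn w .
\]
The constant $C$ is absolute. We may therefore require $C\delta^{1/4}\le1/4$, and then fix $\lambda$ so that $\tn{\mathcal T_1w}\le\frac12\tn w$.

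The other two parts are estimated in the same way. We use \eqref{Rh}, \eqref{L43}, \eqref{source}, the integrability of $(t-s)^{-3/4}$, and
\[
\int_0^t(t-s)^{-1/4}d(s,\tau)^{-1}\,ds\le\Lambda\,d(t,\tau)^{-1/4}.
\]
Absorbing $e^{\lambda T}$ into $\Lambda$, we obtain
\begin{align*}
\tn{\mathcal Tw}&\le\Lambda\eps^{5/2}+\tfrac12\tn w+\Lambda\eps^{-2}\tn w^2,\\
\tn{\mathcal Tw-\mathcal T\tilde w}&\le\Big(\tfrac12+\Lambda\eps^{-2}\big(\tn w+\tn{\tilde w}\big)\Big)\tn{w-\tilde w}.
\end{align*}
For small $\eps$, $\mathcal T$ is a contraction of the ball of radius $4\Lambda\eps^{5/2}$.

Taking $h=0$ shows that the fixed point lies in $L^\infty(0,T;V)$ and satisfies $\|w(t)\|_2\le\Lambda\eps^{5/2}$. By Duhamel's formula it solves \eqref{weq} weakly. Thus $\ua+w$ is a weak solution of \eqref{NS} in $L^\infty(0,T;V)$ with datum $\ua(0)$. By uniqueness, it equals $S_t^{\eps^2}\ua(0)$. \qed

\end{document}
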